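\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath,mathtools}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem*{definition*}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\length}{length}
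\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title{On small set expansion of Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\SL_2(\ZZ)$-orbit graphs of square-tiled surfaces in the stratum $\cH(2)$ have logarithmic diameter. The Weierstrass, Prym and gothic Teichm\"uller curves have a uniform spectral gap up to a bounded number of eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{square-tiled surface} is a closed connected translation surface glued from unit squares. We always assume that it is reduced, meaning that its absolute and relative periods generate $\ZZ[i]$. The group $\SL_2(\ZZ)$ acts on square-tiled surfaces with finite orbits. The \emph{orbit graph} of such a surface is the Schreier graph of its orbit with respect to the generators
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
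$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
Let $\cH(2)$ denote the stratum of genus two translation surfaces with a single cone point.

\begin{definition*}
The members of a family of finite graphs are called small set expanders if there is a constant $c>0$ such that in each of these graphs, every set $S$ containing at most a proportion $c$ of the vertices is joined to its complement by at least $c\abs{S}$ edges.
\end{definition*}

Our main goal is the following theorem.

\begin{theorem}
\label{thm:graphs}
The orbit graphs of the square-tiled surfaces in $\cH(2)$ are small set expanders. Such a graph with $N$ vertices has diameter $O(\log N)$.
\end{theorem}

Since the degrees are bounded, the diameter estimate is optimal up to the constant. Hubert--Leli\`evre \cite{HL} and McMullen \cite{McSpin} showed that for each $n \ge 3$ the surfaces in $\cH(2)$ with $n$ squares form one or two orbits. McMullen conjectured that the resulting graphs are expanders, see \cite{JM1}. In support of the conjecture, Jeffreys and Matheus proved that all but finitely many of them are non-planar \cite{JM1}. They also studied the problem of bounding the diameter and obtained the estimate $O(N^{2/3}\log N)$ \cite{JM2}, which is the best earlier one known to us.

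Theorem \ref{thm:graphs} settles the diameter problem. It falls short of the full expander conjecture, since it does not exclude a sparse cut into two pieces of comparable size.

\subsection*{Teichm\"uller curves}

Let $\cM$ be an affine invariant submanifold in a stratum of unit area translation surfaces $(X,\omega)$, and let $\mu_\cM$ be its affine probability measure \cite{EM,EMM}.

\begin{definition*}
The submanifold $\cM$ is of Prym type if the tangent space to the cone $\RR_{>0}\cM$ at $(X,\omega)$ projects isomorphically onto $L\otimes\CC$, where $L\subset H^1(X,\ZZ)$ is a primitive Hodge substructure of rank four.\footnote{In particular $\cM$ has rank two, has no relative deformations and is defined over $\QQ$. It might cross itself along finitely many closed orbits. We then work on its normalization, so that $L$ is a local system.}
\end{definition*}

In this case the Kontsevich--Zorich cocycle on $L$ has Lyapunov exponents $\pm1$ and $\pm\lambda(\cM)$ with respect to $\mu_\cM$, where $\lambda(\cM)\ge0$. A \emph{Teichm\"uller curve in $\cM$} is the quotient by $\SO(2)$ of a closed $\SL_2(\RR)$-orbit in $\cM$. It is a hyperbolic orbifold of finite area, and we normalize its curvature to be $-1$. By a \emph{domain} we mean a compact subsurface with piecewise smooth boundary, not necessarily connected.

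\begin{theorem}
\label{thm:curves}
Let $\cM$ be of Prym type with $0<\lambda(\cM)<\frac{25}{39}$. There is a constant $c>0$ such that for every Teichm\"uller curve $C$ in $\cM$ and every domain $A\subset C$,
$$ \area(A)\le c\area(C)\quad\Longrightarrow\quad \length(\partial A)\ge c\area(A). $$
\end{theorem}

Theorem \ref{thm:curves} applies to each of the following submanifolds, all of which contain infinitely many arithmetic as well as non-arithmetic Teichm\"uller curves.

\begin{itemize}
\item The stratum $\cH(2)$, containing the Weierstrass curves of Calta and McMullen \cite{Ca,McHilb}. Here $\lambda=\frac13$ by \cite{Ba}.
\item The Prym loci in $\cH(4)$ and $\cH(6)$ \cite{McPrym}. Here $\lambda=\frac15$ and $\lambda=\frac17$ respectively, see \cite{Mo,EKZ}.
\item The gothic locus \cite{MMW}. Here $\lambda=\frac3{13}$ by \cite{MT}.
\end{itemize}

Every Teichm\"uller curve in $\cM$ is mapped to a Hilbert modular surface. We say that two curves have the same \emph{type} if the data defining these surfaces are isomorphic; see \S\ref{sec:hilbert}.

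\begin{cor}
\label{cor:bounded}
Let $\cM$ be as in Theorem \ref{thm:curves}. There are constants $\varepsilon>0$ and $K$ such that
\begin{enumerate}
\item the Laplacian of every Teichm\"uller curve in $\cM$ has at most $K$ eigenvalues in $[0,\varepsilon]$, counted with multiplicity, and
\item $\cM$ contains at most $K$ Teichm\"uller curves of any given type.
\end{enumerate}
\end{cor}

For $\cH(2)$ and the Prym loci the second statement is known from the classifications in \cite{McSpin,LN1,LN2}. It appears to be new for the gothic locus.

\subsection*{On the role of Selberg's property}

The fundamental groups of these curves are typically non-arithmetic, and the arithmetic ones are typically not congruence subgroups \cite{HLnc}. So Selberg's theorem does not apply to them.

The idea we use is taken from Levit's work on Benjamini--Schramm limits of congruence lattices \cite{Le}. He exploits the fact that Selberg's property is uniform over all congruence lattices in a product of groups, commensurable or not, and holds for each factor separately. This uniform gap is then confronted with a weak-$*$ limit of measures. The Hilbert modular groups of varying fields are among his examples.

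We argue along the same lines. Suppose that $A_n\subset C_n$ are domains with short boundary. Their normalized measures converge to $\mu_\cM$. Inside its Hilbert modular surface the curve $C_n$ is locally a graph over the first factor, and the limit measure tells us how steep this graph is: a typical displacement by $t$ in the first factor causes a displacement by about $\lambda t$ in the second. If $\lambda$ is small, then a tube around $A_n$ returns to itself more often than Selberg's property allows, unless it fills a definite part of the surface.

The numerical value of the gap matters. Selberg's bound $\frac3{16}$ would lead to the condition $\lambda<\frac13$ and just miss $\cH(2)$. The number $\frac{25}{39}$ comes from the bounds of Kim--Sarnak \cite{KS} and Blomer--Brumley \cite{BB}.

\subsection*{An application --- gonality}

The \emph{gonality} of $C$ is the least degree of a non-constant map from the smooth compactification of $C$ to $\mathbb{P}^1$. It is at most a constant times $\area(C)$. For modular curves the opposite inequality was deduced from Selberg's theorem by Zograf and Abramovich \cite{Zo,Ab}; see also \cite{EHK}. Small set expansion is enough for this purpose.

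\begin{cor}
\label{cor:gonality}
Let $\cM$ be as in Theorem \ref{thm:curves}. There is a constant $c'>0$ such that every Teichm\"uller curve $C$ in $\cM$ has gonality at least $c'\area(C)$.
\end{cor}

\section{Almost invariant measures}
\label{sec:limit}

From now on $\cM$ is a fixed submanifold of Prym type in a stratum $\cH$. Let $r_\phi\in\SO(2)$ be the rotation by $\phi$ and let $g_t=\mathrm{diag}(e^{t/2},e^{-t/2})$. On every closed orbit $g_t$ induces the unit speed geodesic flow of the Teichm\"uller curve.

\begin{definition*}
A sequence $\mu_n$ of $\SO(2)$-invariant probability measures on $\cM$ is almost invariant if $(g_t)_*\mu_n-\mu_n$ tends to zero in total variation for every $t$.
\end{definition*}

We rely on the following results, see \cite[Theorem 1.4]{EM} and \cite[Propositions 2.13 and 2.16]{EMM}.

\begin{atheorem}[Eskin--Mirzakhani, Eskin--Mirzakhani--Mohammadi]
\label{thm:EMM}
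Every ergodic $\SL_2(\RR)$-invariant probability measure on $\cH$ is the affine measure of one of countably many affine invariant submanifolds. Let $\cN$ be such a submanifold or the empty set. There are an $\SO(2)$-invariant function $f:\cH\setminus\cN\to[1,\infty)$ and a constant $b>0$ such that
\begin{enumerate}
\item the sublevel sets of $f$ are relatively compact in $\cH\setminus\cN$,
\item the function $\log f(gx)-\log f(x)$ is bounded for every $g\in\SL_2(\RR)$, and
\item for every $\varepsilon>0$ there is some $t>0$ with
$$\frac1{2\pi}\int_0^{2\pi}f(g_tr_\phi x)\dd\phi\le\varepsilon f(x)+b\qquad\text{for all } x\in\cH\setminus\cN.$$
\end{enumerate}
\end{atheorem}

For invariant measures the next statement is a case of the equidistribution theorem of \cite{EMM}. We need it for measures carried by small parts of closed orbits.

\begin{prop}
\label{prop:limit}
Let $\mu_n$ be an almost invariant sequence of measures carried by pairwise distinct closed orbits in $\cM$. Then $\mu_n$ converges to $\mu_\cM$ in the weak-$*$ topology.
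\end{prop}

\begin{proof}
Let $\cN$ be a closed orbit or the empty set, so that $\mu_n(\cN)=0$ for all large $n$. Fix $0<\varepsilon<\frac12$ and take $f,b$ and $t$ as in Theorem \ref{thm:EMM}. Consider the bounded function
$$\beta(x)=\log f(g_tx)-\log f(x).$$
Since $g_tr_{\pi/2}=r_{\pi/2}g_{-t}$ we have $\beta(r_{\pi/2}g_tx)=-\beta(x)$. Almost invariance therefore gives $\int\beta\dd\mu_n\to0$. On the other hand, averaging over $\SO(2)$ and using Jensen's inequality we get
$$\int\beta\dd\mu_n\le\int\log\Big(\varepsilon+\frac bf\Big)\dd\mu_n\le\log(1+b)+\log(2\varepsilon)\,\mu_n(\{f\ge b/\varepsilon\}).$$
It follows that
$$\limsup_n\mu_n(\{f\ge b/\varepsilon\})\le\frac{\log(1+b)}{\abs{\log(2\varepsilon)}}.$$
The right-hand side tends to zero with $\varepsilon$. So every accumulation point $\mu$ of the sequence is a probability measure giving no mass to any closed orbit. It is invariant under $g_t$ and $\SO(2)$, and hence under $\SL_2(\RR)$.

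The tangent space to the cone over an affine invariant submanifold of $\cM$ injects into $L\otimes\CC$, and its image is symplectic \cite{AEM}. For a proper submanifold it must have dimension two, which means that the submanifold is a closed orbit. By Theorem \ref{thm:EMM} almost every ergodic component of $\mu$ is equal to $\mu_\cM$.
\end{proof}

\section{Hilbert modular surfaces and the Selberg property}
\label{sec:hilbert}

\subsection*{Modular embeddings}

We recall a construction of McMullen \cite{McHilb}. At every point $(X,\omega)\in\cM$ there is a symplectic splitting
$$L\otimes\RR=V_1\oplus V_2,\qquad V_1=\langle\mathrm{Re}\,\omega,\mathrm{Im}\,\omega\rangle,\quad V_2=V_1^\perp.$$
Both summands are real Hodge substructures, and they are flat along the $\SL_2(\RR)$-orbit. Let $\HH_i$ be the hyperbolic plane of complex structures on $V_i$ compatible with the symplectic form. The Hodge structure on $V_1$ identifies the Teichm\"uller disc of $(X,\omega)$ with $\HH_1$. The Hodge structure on $V_2$ then defines a holomorphic map
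$$h:\HH_1\to\HH_2,$$
which is $1$-Lipschitz by the Schwarz lemma.

Suppose that $(X,\omega)$ generates a Teichm\"uller curve $C$. Then $C=\Aff\backslash\HH_1$, where $\Aff$ is the group of orientation preserving affine automorphisms of $(X,\omega)$ that preserve $L$. The \emph{type} of $C$ is the isomorphism class of the symplectic lattice $L$ together with the ordered splitting $(V_1,V_2)$. It determines the group and the orbifold
$$\Gamma=\Sp(L)\cap\big(\SL(V_1)\times\SL(V_2)\big),\qquad Y=\Gamma\backslash(\HH_1\times\HH_2).$$
The group $\Aff$ acts on $L$ through $\Gamma$ and the map $h$ is equivariant. So $z\mapsto(z,h(z))$ induces a map $C\to Y$.

Let $\varphi\in\Aff$ be pseudo-Anosov. The endomorphism $\varphi+\varphi^{-1}$ of $L$ acts on $V_i$ by the scalar $\mathrm{tr}(\varphi|V_i)$. These two scalars are different, as the leading eigenvalue of $\varphi$ on cohomology is simple \cite{McHilb}. Therefore $k=\QQ[\varphi+\varphi^{-1}]$ is either a real quadratic field or $\QQ\times\QQ$, and $L\otimes\QQ\cong k^2$. The group $\Gamma$ is the stabilizer of the lattice $L$ in $\SL_2(k)$. In particular it is a congruence lattice in $\SL_2(\RR)\times\SL_2(\RR)$.

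We say that $C$ is \emph{split} if $k=\QQ\times\QQ$. Square-tiled surfaces belong to this case. The projection $\Gamma_i$ of $\Gamma$ to $\SL(V_i)$ is then a congruence subgroup of $\SL_2(\QQ)$, and $Y$ fibers over each of the modular curves $Y_i=\Gamma_i\backslash\HH_i$.

\subsection*{The uniform gap}

Let $\Delta_i$ be the non-negative Laplacian in the $i$-th variable, acting on $L^2(Y)$. Let $E_i$ be the orthogonal projection onto the functions depending only on the $i$-th variable. So $E_1$ projects onto $\ker\Delta_2$ and $E_2$ projects onto $\ker\Delta_1$. In the split case $E_i$ is the average over the fibers of $Y\to Y_i$. Otherwise $\Gamma$ is irreducible and $E_i$ is the average over $Y$.

\begin{atheorem}[Kim--Sarnak \cite{KS}, Blomer--Brumley \cite{BB}]
\label{thm:Selberg}
Let $\theta=\frac7{64}$. The non-zero spectrum of the Laplacian on any congruence modular curve is contained in $[\frac14-\theta^2,\infty)$. The same is true of $\Delta_1$ and $\Delta_2$ on $L^2(Y)$, for every $k$ as above and every congruence subgroup $\Gamma$ of $\SL_2(k)$.
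\end{atheorem}

For $k=\QQ\times\QQ$ the second statement follows from the first, since $Y$ is finitely covered by a product of two congruence modular curves.

Let $S_t$ be the operator that \emph{averages} over circles of radius $t$ in the first variable. Let $B_R$ be the operator that \emph{integrates} over discs of radius $R$ in the second variable. All inner products and norms on $Y$ are taken with respect to the Riemannian volume.

\begin{lemma}
\label{lem:spectral}
There is an absolute constant $D$ such that for all $t,R\ge0$ and every real function $F\in L^2(Y)$,
$$\langle S_tB_RF,F\rangle\le De^{-(\frac12-\theta)t+(\frac12+\theta)R}\norm{F}_2^2+\pi e^R\big(\norm{E_1F}_2^2+\norm{E_2F}_2^2\big).$$
\end{lemma}

\begin{proof}
The circle average of radius $s$ is the function of the Laplacian given by the spherical function. On $[\frac14-\theta^2,\infty)$ this function is uniformly $O(e^{-(\frac12-\theta)s})$. Hence on the range of $(1-E_1)(1-E_2)$ we have $\norm{S_t}=O(e^{-(\frac12-\theta)t})$. Integrating against $2\pi\sinh s\dd s$ gives $\norm{B_R}=O(e^{(\frac12+\theta)R})$ on that range. On its orthogonal complement use the trivial bound $\norm{S_tB_R}\le\pi e^R$. The lemma follows because $S_t,B_R,E_1$ and $E_2$ commute.
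\end{proof}

\subsection*{The split case}

The terms $E_iF$ require an additional argument when $C$ is split. We have to know that a domain with short boundary cannot be concentrated over a small part of $Y_1$ or of $Y_2$.

Theorem \ref{thm:Selberg} and Buser's inequality \cite{Bu,Led} show that the Cheeger constants of all congruence modular curves are at least some absolute constant $\eta>0$. In the presence of orbifold points one first passes to a torsion-free congruence cover.

\begin{lemma}
\label{lem:flat}
Let $p:C\to Z$ be a holomorphic map of orbifolds to a congruence modular curve, and let $\norm{p'}$ be the norm of its derivative in the hyperbolic metrics. For every domain $A\subset C$ and every $\kappa_0>0$ there is a set $P\subset A$ of area at most $\frac{2}{\eta\kappa_0}\length(\partial A)$ with the following property. The area measure on
$$\{z\in A\setminus P\;:\;\norm{p'(z)}^2\ge\kappa_0\}$$
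pushes forward to a measure on $Z$ with density at most $\frac{4\area(A)}{\kappa_0\area(Z)}$.
\end{lemma}

\begin{proof}
We may assume that $p$ is non-constant. Let $N(y)$ be the number of preimages of $y\in Z$ in $A$. It is the density of the push-forward of the measure $\norm{p'}^2\dd z$ on $A$. Since $\norm{p'}\le1$ we have $\int N\le\area(A)$. A median $N_0$ of $N$ therefore satisfies $N_0\le2\area(A)/\area(Z)$.

Apart from finitely many points, the function $N$ jumps only across the curve $p(\partial A)$, and by at most the multiplicity of that curve. Its total variation is thus at most $\length(\partial A)$. The co-area formula and the definition of the Cheeger constant give
$$\int_{\{N>2N_0\}}N\le2\int_Z\abs{N-N_0}\le\frac2\eta\length(\partial A).$$
Let $P$ consist of the points $z\in A$ with $\norm{p'(z)}^2\ge\kappa_0$ and $N(p(z))>2N_0$. Then $\kappa_0\area(P)$ is bounded by the integral on the left. The density in the statement is at most $2N_0/\kappa_0$.
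\end{proof}

\section{Tubes around Teichm\"uller curves}
\label{sec:tubes}

Let $C$ be a Teichm\"uller curve in $\cM$ and $A\subset C$ a Borel set. Choose a Borel set $\widehat A\subset\HH_1$ projecting bijectively onto $A$. The \emph{tube} over $A$ is
$$U_A=\{(z,w)\in\HH_1\times\HH_2\;:\;z\in\widehat A,\ d(w,h(z))<1\}.$$
For $y\in Y$ let $F_A(y)$ be the number of points of $U_A$ lying over $y$. In other words, $F_A$ is the density of the push-forward of the volume of $U_A$. Writing $v$ for the area of a hyperbolic disc of radius one, we have
\begin{equation}
\label{eq:mass}
\int_YF_A=v\area(A).
\end{equation}
The next lemma is where we use the absence of relative deformations in $\cM$.

\begin{lemma}
\label{lem:tube}
For every compact $\SO(2)$-invariant set $\cK\subset\cM$ there is a constant $m$ with the following property. Let $C_j$ be distinct Teichm\"uller curves of the same type, and let $A_j\subset C_j$ be Borel sets lying in $\SO(2)\backslash\cK$. Then $\sum_jF_{A_j}\le m$ on their common Hilbert modular surface $Y$.
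\end{lemma}

\begin{proof}
Let $\cD$ be the bundle over $\cM$ whose fiber is the plane $\HH_2$ of compatible complex structures on $V_2$. Let $\cB$ be the manifold of triples $(a_1,a_2,J)$, where $a_1,a_2\in L\otimes\RR$ have symplectic product one and $J$ is a compatible complex structure on $\{a_1,a_2\}^\perp$. The group $\Sp(L)$ acts properly on $\cB\cong\Sp_4(\RR)/\SO(2)$. Consider the map
$$\Pi:\cD\to\Sp(L)\backslash\cB,\qquad(X,\omega,J)\mapsto(\mathrm{Re}\,\omega,\mathrm{Im}\,\omega,J).$$
Since $\cM$ is of Prym type, the class of $\omega$ in $L\otimes\CC$ is a local coordinate on the cone over $\cM$. So $\Pi$ is a local diffeomorphism in orbifold charts.

Let $\cD_\cK\subset\cD$ be the set where $(X,\omega)\in\cK$ and $J$ is within distance one of the Hodge structure. This set is compact. Covering it by finitely many charts, we see that the fibers of $\Pi$ on $\cD_\cK$ have bounded cardinality.

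Every point of a tube $U_{A_j}$ determines a point of $\SO(2)\backslash\cD_\cK$. On the disjoint union of the tubes this assignment is boundedly many to one, because the automorphism group of $X$ has order bounded in terms of the genus. Finally, if two points of the tubes lie over the same point of $Y$, then the corresponding points of $\SO(2)\backslash\cD_\cK$ have representatives in $\cD_\cK$ with the same image under $\Pi$. As $\Pi$ commutes with rotations, the representative of the first point may be prescribed. The lemma follows.
\end{proof}

\begin{prop}
\label{prop:area}
There is a constant $D_1$ such that the Teichm\"uller curves in $\cM$ of any given type have total area at most $D_1\vol(Y)$.
\end{prop}

\begin{proof}
Choose a compact $\SO(2)$-invariant set $\cK$ whose interior has $\mu_\cM$-measure greater than $\frac12$. By Proposition \ref{prop:limit} all but finitely many closed orbits have at least half of their mass in $\cK$. After enlarging $\cK$ this holds for all of them. Let $A_j$ be the part of $C_j$ lying in $\SO(2)\backslash\cK$. Equation \eqref{eq:mass} and Lemma \ref{lem:tube} give $\frac v2\sum_j\area(C_j)\le m\vol(Y)$.
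\end{proof}

\section{Lyapunov exponents and a proof of Theorem \ref{thm:curves}}
\label{sec:proof}

Assume from now on that $0<\lambda<\frac{25}{39}$, where $\lambda=\lambda(\cM)$. Fix a number $\lambda'$ with
\begin{equation}
\label{eq:lambda}
\lambda<\lambda'<\frac{25}{39}=\frac{\frac12-\theta}{\frac12+\theta}.
\end{equation}

Given $x\in\cM$ let $z$ and $z_t$ be the points of its Teichm\"uller disc corresponding to $x$ and $g_tx$. Define
$$\ell_t(x)=d(h(z),h(z_t))\qquad\text{and}\qquad\kappa(x)=\norm{h'(z)}^2.$$
Both functions are continuous on $\cM$. The first is twice the logarithm of the Hodge operator norm of the Kontsevich--Zorich cocycle on $V_2$. The same quantity for $V_1$ equals $t$. So by the theorem of Oseledets
\begin{equation}
\label{eq:Oseledets}
\ell_t(x)/t\xrightarrow{t\to\infty}\lambda\qquad\text{for $\mu_\cM$-almost every $x$.}
\end{equation}
As $\lambda>0$, the holomorphic map $h$ is non-constant on almost every disc. Hence $\kappa>0$ almost everywhere.

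\begin{prop}
\label{prop:main}
There is a constant $c_0>0$ such that for every Teichm\"uller curve $C$ in $\cM$ with Hilbert modular surface $Y$ and every domain $A\subset C$,
$$\area(A)\le c_0\vol(Y)\quad\Longrightarrow\quad\length(\partial A)\ge c_0\area(A).$$
\end{prop}

\begin{proof}
Suppose not. Then there are domains $A_n\subset C_n$ of area $a_n>0$ with
\begin{equation}
\label{eq:contra}
\length(\partial A_n)/a_n\to0\qquad\text{and}\qquad a_n/\vol(Y^{(n)})\to0,
\end{equation}
where $Y^{(n)}$ is the Hilbert modular surface of $C_n$. A single hyperbolic orbifold of finite area has positive Cheeger constant, so no curve occurs infinitely often. We may assume that the $C_n$ are pairwise distinct.

\emph{The limit.} Let $\mu_n$ be the normalized Haar measure on the part of the closed orbit lying over $A_n$. The unit tangent vectors to $C_n$ whose geodesic meets $\partial A_n$ within time $t$ have Liouville measure $O(\abs{t}\length(\partial A_n))$. By \eqref{eq:contra} the sequence $\mu_n$ is almost invariant, and by Proposition \ref{prop:limit} it converges to $\mu_\cM$.

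\emph{The constants.} Choose a compact $\SO(2)$-invariant set $\cK\subset\{\kappa>0\}$ whose interior has $\mu_\cM$-measure greater than $0.95$. Let $\kappa_0\in(0,1]$ be the minimum of $\kappa$ on $\cK$, and let $m$ be the constant of Lemma \ref{lem:tube}. By \eqref{eq:lambda} and \eqref{eq:Oseledets} we can fix $t$ so large that, with $R=\lambda't+2$,
\begin{equation}
\label{eq:t}
\mu_\cM(\{\ell_t<\lambda't\})>0.9\qquad\text{and}\qquad Dme^{-(\frac12-\theta)t+(\frac12+\theta)R}\le\frac v4.
\end{equation}
None of these constants depends on $n$.

\emph{The test function.} Let $A'_n$ be the part of $A_n$ lying in $\SO(2)\backslash\cK$. If $C_n$ is split, remove from $A'_n$ the two sets $P$ given by Lemma \ref{lem:flat} for the maps $p_i:C_n\to Y^{(n)}_i$ induced by $z\mapsto z$ and by $h$. Note that $\norm{p_1'}^2=1$ and $\norm{p_2'}^2=\kappa$. The removed sets have area $o(a_n)$. In either case $\area(A'_n)\ge0.9a_n$ for all large $n$. Put $F_n=F_{A'_n}$.

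\emph{The upper bound.} Equation \eqref{eq:mass} and Lemma \ref{lem:tube} give $\norm{F_n}_2^2\le mva_n$. We claim that for $i=1,2$
\begin{equation}
\label{eq:marginal}
\norm{E_iF_n}_\infty\le\frac{4va_n}{\kappa_0\vol(Y^{(n)})}.
\end{equation}
If $C_n$ is not split this follows from \eqref{eq:mass}. Assume that it is split. By Lemma \ref{lem:flat} the area measure of $A'_n$ pushes forward under $p_i$ to a measure with density $\rho_i\le4a_n/(\kappa_0\area(Y_i^{(n)}))$. The volume of the tube pushes forward to $Y_1^{(n)}$ with density $v\rho_1$, and to $Y_2^{(n)}$ with density $B_1\rho_2\le v\norm{\rho_2}_\infty$. The function $E_iF_n$ is the quotient of this density by the constant $\vol(Y^{(n)})/\area(Y_i^{(n)})$. This proves \eqref{eq:marginal}.

The function $E_iF_n$ is non-negative with integral at most $va_n$. So Lemma \ref{lem:spectral}, together with \eqref{eq:t} and \eqref{eq:marginal}, gives
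\begin{equation}
\label{eq:upper}
\langle S_tB_RF_n,F_n\rangle\le v^2a_n\left(\frac14+\frac{8\pi e^R}{\kappa_0}\cdot\frac{a_n}{\vol(Y^{(n)})}\right).
\end{equation}

\emph{The lower bound.} Call $x$ \emph{good} if both $x$ and $g_tx$ lie over $A'_n$ and $\ell_t(x)<\lambda't$. Each of these three conditions fails with $\mu_n$-probability at most $0.1+o(1)$. For the second one we use almost invariance. For the third we use \eqref{eq:t} and weak-$*$ convergence, the condition being open. Hence the good points have $\mu_n$-measure at least $\frac12$ for all large $n$.

Let $x$ be good, with corresponding points $z\in\widehat{A'_n}$ and $z_t\in\HH_1$. Regard $F_n$ as a $\Gamma$-invariant function on $\HH_1\times\HH_2$. Since $h$ is equivariant and $z_t$ lies over $A'_n$, we have $F_n(z_t,w')\ge1$ for all $w'$ in the unit disc around $h(z_t)$. If $d(w,h(z))<1$ then that disc lies within distance $R$ of $w$, and therefore $B_RF_n(z_t,w)\ge v$. The operator $S_t$ averages over the direction of $x$ at $z$. We obtain
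\begin{equation}
\label{eq:lower}
\langle S_tB_RF_n,F_n\rangle=\int_{\widehat{A'_n}}\int_{d(w,h(z))<1}S_tB_RF_n(z,w)\dd w\dd z\ge\frac12v^2a_n.
\end{equation}

In view of \eqref{eq:contra}, the estimates \eqref{eq:upper} and \eqref{eq:lower} are incompatible for large $n$.
\end{proof}

By Proposition \ref{prop:area} every Teichm\"uller curve satisfies $\area(C)\le D_1\vol(Y)$. Theorem \ref{thm:curves} follows from Proposition \ref{prop:main} with $c=\min(c_0,c_0/D_1)$.

\section{Orbit graphs, small eigenvalues and gonality}
\label{sec:consequences}

Throughout this section $c<1$ is a constant for which Theorem \ref{thm:curves} holds.

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Take $\cM=\cH(2)$. The Veech group of a reduced square-tiled surface is its stabilizer in $\SL_2(\ZZ)$. It contains $-1$ because of the hyperelliptic involution. So the Teichm\"uller curve $C$ is tiled by $N$ copies of the standard fundamental domain of the modular group. The tiles correspond to the vertices of the orbit graph and the side pairings to its edges.

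Let $S$ be a set of at most $cN$ vertices, joined to its complement by $e$ edges. Let $A$ be the union of the corresponding tiles, each truncated at height $y_0=4/c$. Then
$$\frac{\abs S}2\le\area(A)\le c\area(C)\qquad\text{and}\qquad\length(\partial A)\le\frac{\abs S}{y_0}+(2+\log y_0)e.$$
Theorem \ref{thm:curves} gives $e\ge c_1\abs S$ with $c_1=c/(8+4\log y_0)$. This is small set expansion.

All degrees are at most four. A ball with at most $cN$ vertices therefore grows by a factor of at least $1+c_1/4$ when its radius is increased by one. So there is a radius $r=O(\log N)$ at which every ball has more than $cN$ vertices. The balls of radius $r$ centered at intervals of $2r+1$ along a shortest path are disjoint, so there are fewer than $1/c$ of them. The graph is connected, and its diameter is thus at most $(2r+1)/c$.
\end{proof}

The same proof applies to the square-tiled surfaces in the Prym and gothic loci, all of which admit an involution with derivative $-1$.

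For the corollaries we use the functional form of Theorem \ref{thm:curves}. If $u\in L^2(C)$ is locally Lipschitz and the set $\{u\ne0\}$ has area at most $c\area(C)$, then
\begin{equation}
\label{eq:Cheeger}
\int_C\abs{\nabla u}^2\ge\frac{c^2}4\int_Cu^2.
\end{equation}
For smooth $u$ of compact support this is Cheeger's argument: apply the co-area formula to $u^2$ and then the Cauchy--Schwarz inequality. The general case follows by cutting off $\max(\abs u-\delta,0)$ far in the cusps, smoothing, and letting $\delta\to0$.

\begin{proof}[Proof of Corollary \ref{cor:bounded}]
For the first statement we use the localization method of Lee, Oveis Gharan and Trevisan \cite{LOT}. Fix an integer $j\ge1/c$ and put $q=6j+2$. Suppose that $C$ has $q$ orthonormal real eigenfunctions with eigenvalues at most $\varepsilon$, and let $\Phi:C\to\RR^q$ be the map that they define. Let $\sigma$ be the push-forward of the measure $\abs\Phi^2\dd z$ to the unit sphere under $\Phi/\abs\Phi$. It has total mass $q$, and $\int\langle\xi_0,\xi\rangle^2\dd\sigma(\xi)=1$ for every unit vector $\xi_0$. In particular a set of diameter at most $\frac12$ has mass less than $2$.

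Tile $\RR^q$ by cubes of diameter $\frac12$ and shrink each cube about its center to half of its volume. For a suitable translate of the tiling the shrunken cubes carry mass at least $q/2=3j+1$. They can then be grouped into $j$ sets $Q_1,\dots,Q_j$, each of mass at least one. The distance between any two of these sets is at least some $\delta>0$ depending only on $q$. The functions
$$u_i=\abs\Phi\cdot\max\Big(0,\,1-\frac2\delta\,\mathrm{dist}\big(\Phi/\abs\Phi,Q_i\big)\Big)$$
are non-zero on disjoint sets. They satisfy $\int u_i^2\ge1$ and $\abs{\nabla u_i}\le(1+2/\delta)\abs{\nabla\Phi}$. Inequality \eqref{eq:Cheeger} applies to at least one of them, so that $(1+2/\delta)^2q\varepsilon\ge c^2/4$. This fails once $\varepsilon$ is small enough in terms of $c$.

For the second statement apply Proposition \ref{prop:main} to the complement in $C$ of arbitrarily small horoball neighborhoods of the cusps. The boundary length tends to zero, so $\area(C)\ge c_0\vol(Y)$. By Proposition \ref{prop:area} there are at most $D_1/c_0$ curves of each type.
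\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gonality}]
We use the test functions of Korevaar \cite{Ko} in the form given by Grigor'yan, Netrusov and Yau \cite{GNY}. There is an absolute constant $D_2$ such that for every finite non-atomic Borel measure $\nu$ on $\mathbb P^1$ and every $j$ there are Lipschitz functions $w_1,\dots,w_j$ that are non-zero on disjoint sets and satisfy
$$\int_{\mathbb P^1}\abs{\nabla w_i}^2\le D_2\qquad\text{and}\qquad\int w_i^2\dd\nu\ge\frac{\nu(\mathbb P^1)}{D_2\,j}.$$

Let $\psi$ be a map of degree $\gamma$ from the compactification of $C$ to $\mathbb P^1$. Take $\nu$ to be the push-forward of hyperbolic area and $j=\lceil1/c\rceil$. By conformal invariance each function $w_i\circ\psi$ has Dirichlet energy at most $\gamma D_2$. Inequality \eqref{eq:Cheeger} applies to at least one of them and gives
$$\gamma\ge\frac{c^2}{4D_2^2\,j}\area(C),$$
as required.
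\end{proof}

\end{document}
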